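\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cH}{\mathcal H}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fh}{\mathfrak h}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\cov}{Cov}
\DeclareMathOperator{\gap}{gap}
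\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The Anderson Hamiltonian in the planar free field]{Localisation and eigenvalue statistics throughout the spectrum of the Anderson Hamiltonian with a planar Gaussian free field potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Anderson Hamiltonian on $\Z^2$ whose potential is the discrete Gaussian free field, at arbitrarily weak disorder. In infinite volume, the operator has simple pure point spectrum and is dynamically localised, with no restriction on the energy. In a large box, consider any energy that is a fixed fraction, smaller than one, of the maximum of the field; the centre of the spectrum is included. On the scale of the level spacing, the nearby eigenvalues and their localisation centres converge to a Poisson process whose intensity is an explicit multiple of a Liouville measure, and the eigenfunctions are localised on the scale of the lattice. At the top of the spectrum the limit is a decorated Poisson process directed by the critical Liouville measure, which settles a question of Cannizzaro, Labb\'e and van Zuijlen. The main tool is a thickening argument for level sets, which shows that the free field builds wide potential barriers on many scales.
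\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

This article studies the random operator $\kappa\Delta+\xi$, on $\Z^2$ or on a large box, when the potential $\xi$ is a discrete Gaussian free field (DGFF). Here
\[
\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))\;,
\]
and $\kappa>0$ is an arbitrary constant. The strength of the disorder is $1/\kappa$, and we never assume that it is large.

Operators of this form go back to Anderson~\cite{An58}. For i.i.d.\ potentials with a regular law, localisation is known at large disorder and near spectral edges, see~\cite{AW15}, and in these regimes the local eigenvalue statistics are Poisson~\cite{Mo81,Mi96,GK14}. The largest eigenvalues in a growing box are described in~\cite{As08,BK16}. In dimension two, localisation is predicted at all energies and at every disorder~\cite{AALR79}. Pure point spectrum in this generality, for i.i.d.\ uniform potentials, is the main result of the recent preprint~\cite{OA26}.

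For correlated potentials in dimension at least two, the results on localisation and level statistics that we know of concern large disorder or extreme energies~\cite{vDK91,FLM00,Kl12}. Cannizzaro, Labb\'e and van Zuijlen~\cite{CLvZ25} described the top of the spectrum for stationary Gaussian potentials whose correlations decay faster than $1/\log|x|$. The limit is the same Poisson process as for independent potentials. Their class contains the DGFF in dimensions $d\ge3$, and they ask what happens for the DGFF in dimension two.

The planar field is not stationary, its correlations do not decay, and its high points gather on random fractals. We address the following questions.
\begin{enumerate}[label=(\arabic*)]
\item Is the operator localised, and at which energies?
\item What are the local statistics of the eigenvalues, and where do the eigenfunctions live?
\item How does the top of the spectrum relate to the maxima of the field?
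\end{enumerate}
Question (3) is the one raised in~\cite{CLvZ25}. Most of our work goes into (1) and (2), since the sites whose potential matches a given energy are then no longer isolated.

\subsection{The potential}

We write $|x|$ for the $\ell^\infty$-norm and $B_r(x)=\{y\in\Z^2:|y-x|\le r\}$, $B_r=B_r(0)$. For a finite set $\Lambda\subset\Z^2$, let $G^\Lambda$ be the Green function of the simple random walk killed outside $\Lambda$, that is, the inverse of $-\Delta/4$ on $\ell^2(\Lambda)$. The DGFF in $\Lambda$ is the centred Gaussian field with covariance $G^\Lambda$, extended by $0$. We let $\xi_L$ be the DGFF in
\[
Q_L=\{x\in\Z^2:|x|<L/2-1\}\;,\qquad\text{and we set}\quad D=(-\tfrac12,\tfrac12)^2\;.
\]
In infinite volume we use the field $\zeta$ pinned at the origin. It is centred and Gaussian with covariance $\fa(x)+\fa(y)-\fa(x-y)$, where $\fa$ is the potential kernel of the walk. Put
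\[
g=\frac2\pi\;,\qquad \alpha=\frac2{\sqrt g}\;,\qquad m_L=2\sqrt g\log L-\frac34\sqrt g\log\log L\;.
\]
The maximum of $\xi_L$ is $m_L+O(1)$, and $m_L\sim\alpha g\log L$.

\begin{definition}
A real sequence $(a_L)$ is an \emph{energy of type} $t\in[0,\alpha)$ if $a_L/(g\log L)\to t$. We then set
\[
K_L=\frac{L^2}{\sqrt{\log L}}\exp\Big(-\frac{a_L^2}{2g\log L}\Big)=L^{2-2t^2/\alpha^2+o(1)}\;.
\]
\end{definition}

The \emph{shape} of the field at $x$ is $\psi_{L,x}=\xi_L(x)-\xi_L(x+\cdot)$. Let $y_{1,L},y_{2,L},\dots$ be the sites of $Q_L$ at which $\xi_L$ is maximal over the surrounding Euclidean ball of radius $\sqrt L$, listed by decreasing height. We use three results of Biskup and Louidor and of Ding and Zeitouni.

\begin{proposition}\label{p:input}
There are random finite non-zero measures $Z_t$ on $D$, $t\in(0,\alpha]$, and a law $\nu$ on $[0,\infty)^{\Z^2}$ under which $\psi(x)\to\infty$ as $|x|\to\infty$, with the following properties.
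\begin{enumerate}[label=\normalfont(\roman*)]
\item \cite[Thm.~2.1]{BL19} Let $(a_L)$ be of type $t\in(0,\alpha)$ and $f\in C(\overline D)$. Let $\Phi(u,\psi)$ be bounded and continuous, depend on finitely many coordinates of $\psi$, and vanish for $|u|$ large.\footnote{The reference is phrased in terms of vague convergence. A compact cut-off in $\psi$ is removed by a first moment bound: given $\xi_L(x)=a_L+O(1)$ at a site far from the boundary, each coordinate of $\psi_{L,x}$ is Gaussian with bounded mean and variance.} Then, in law,
\begin{equation}\label{e:BL}
\frac1{K_L}\sum_{x\in Q_L}f(x/L)\,\Phi\big(\xi_L(x)-a_L,\psi_{L,x}\big)\longrightarrow Z_t(f)\int_\R\E\big[\Phi(u,\zeta+t\fa)\big]e^{-tu}\dd u\;.
\end{equation}
\item \cite[Thm.~2.1]{BL18} The sequence $(y_{i,L}/L,\ \xi_L(y_{i,L})-m_L,\ \psi_{L,y_{i,L}})_{i\ge1}$ converges in law, for the product topology, to the atoms $(z_i,u_i,\psi_i)_{i\ge1}$, $u_1>u_2>\cdots$, of a Poisson process with random intensity $Z_\alpha(\mathrm dx)\otimes e^{-\alpha u}\mathrm du\otimes\nu(\mathrm d\psi)$.
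\item \cite[Thm.~1.1]{DZ14} For every $M$, the probability that two sites of $\{\xi_L\ge m_L-M\}$ lie at a distance in $[r,L/r]$ vanishes as $L\to\infty$ and then $r\to\infty$.
\end{enumerate}
\end{proposition}

The measure $Z_t$ is a multiple of the Liouville measure of $D$ with parameter $t$, which is subcritical for $t<\alpha$ and critical for $t=\alpha$~\cite{BL19,BL20}. We let $Z_0$ be $(2\pi g)^{-1/2}$ times the Lebesgue measure on $D$. With this convention \eqref{e:BL} also holds for $t=0$, see Appendix~\ref{a:zero}.

\subsection{Main results}

Throughout, $\kappa>0$ is fixed and arbitrary. Our decay estimates are expressed in terms of
\[
\fd(s)=\exp\big(-\exp\big((\log s)^{1/3}\big)\big)\;,\qquad s\ge1\;,
\]
which vanishes faster than any power of $s$. We start with the self-adjoint operator $\cH=\kappa\Delta+\zeta$ on $\ell^2(\Z^2)$.

\begin{theorem}[Complete localisation]\label{t:inf}
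Almost surely, $\cH$ has simple pure point spectrum, and for every $x\in\Z^2$ there is a random $C_x<\infty$ such that
\begin{equation}\label{e:corr}
\sup_{F\ \mathrm{Borel},\ |F|\le1}\big|\langle\delta_y,F(\cH)\delta_x\rangle\big|\le C_x\,\fd(1+|y|)\qquad\text{for all }y\in\Z^2\;.
\end{equation}
In particular, every eigenfunction is $O(\fd(|y|))$ at infinity, and for every $p>0$ we have $\sup_{\tau\in\R}\sum_y|y|^p|\langle\delta_y,e^{-i\tau\cH}\delta_x\rangle|^2<\infty$.
\end{theorem}

Next, let $\cH_L=\kappa\Delta+\xi_L$ on $Q_L$ with Dirichlet boundary conditions. Its eigenvalues are $\lambda_{1,L}\ge\lambda_{2,L}\ge\cdots$, with orthonormal eigenfunctions $\varphi_{k,L}$. Let $x_{k,L}$ be a site that maximises $|\varphi_{k,L}|$, and take $\varphi_{k,L}(x_{k,L})>0$. Let $X$ be the continuous-time walk with generator $\kappa\Delta$ started at $0$, and define
\begin{equation}\label{e:c}
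c_\kappa(t)=\mathbf E\Big[\exp\Big(-\frac12\int_0^t\!\!\int_0^t\fa(X_s-X_{s'})\dd s\dd s'\Big)\1_{\{X_t=0\}}\Big]\in(0,1]\;.
\end{equation}

\begin{theorem}[Eigenvalue statistics]\label{t:stat}
Let $(a_L)$ be an energy of type $t\in[0,\alpha)$. Then
\[
\cP_L=\sum_k\delta_{(x_{k,L}/L,\ K_L(\lambda_{k,L}-a_L))}
\]
converges in law, for the vague topology on $\overline D\times\R$, to a Poisson process with random intensity $c_\kappa(t)Z_t(\mathrm dx)\otimes\mathrm du$.
\end{theorem}

\begin{theorem}[Localisation of the eigenfunctions]\label{t:loc}
Let $(a_L)$ be an energy of type $t\in[0,\alpha)$, and let $M,\eps>0$. There is $\rho<\infty$ such that for all large $L$, with probability at least $1-\eps$, every $k$ with $|\lambda_{k,L}-a_L|\le M/K_L$ satisfies
\[
|\varphi_{k,L}(y)|\le\fd(|y-x_{k,L}|)+L^{-10}\qquad\text{whenever }|y-x_{k,L}|\ge\rho\;.
\]
\end{theorem}

The case $t=0$ includes every fixed energy, and the limit is then a homogeneous Poisson process. For $t>0$ the localisation centres sample the Liouville measure, and the mean level spacing stays random in the limit. Conjugating by $(-1)^{x_1+x_2}$ shows that the law of the spectrum is symmetric about $-4\kappa$, so the lower half of the spectrum is covered as well.

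We turn to the top of the spectrum. For $\nu$-almost every $\psi$, the operator $\kappa\Delta-\psi$ on $\ell^2(\Z^2)$ has compact resolvent. Call its eigenvalues $0\ge\mu_1(\psi)>\mu_2(\psi)\ge\cdots$. With the notation of Proposition~\ref{p:input}(ii), let $p_1\ge p_2\ge\cdots$ be the ordered family $(u_i+\mu_j(\psi_i))_{i,j\ge1}$, and let $\ell_\infty(k)$ be the index $i$ that produces $p_k$. Let $\ell_L(k)$ be the index $i$ for which $y_{i,L}$ is closest to $x_{k,L}$.

\begin{theorem}[Top of the spectrum]\label{t:top}
In law, for the product topology,
\[
\big(x_{k,L}/L,\ \lambda_{k,L}-m_L,\ \ell_L(k)\big)_{k\ge1}\longrightarrow\big(z_{\ell_\infty(k)},\ p_k,\ \ell_\infty(k)\big)_{k\ge1}\;.
\]
Jointly with this, $\varphi_{1,L}(y_{\ell_L(1),L}+\cdot)$ converges in law in $\ell^2(\Z^2)$ to the positive normalised principal eigenfunction of $\kappa\Delta-\psi_{\ell_\infty(1)}$. For every $k$, the family $\varphi_{k,L}(x_{k,L}+\cdot)$ is tight in $\ell^2(\Z^2)$. In particular,
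\[
\P(\lambda_{1,L}\le m_L+u)\longrightarrow\E\exp\Big(-\frac1\alpha Z_\alpha(D)\,e^{-\alpha u}\int e^{\alpha\mu_1(\psi)}\nu(\mathrm d\psi)\Big)\;.
\]
\end{theorem}

In contrast with~\cite{CLvZ25}, each peak carries a whole cluster of eigenvalues, and the intensity is random. The ranks $\ell_\infty(k)$ are the counterpart of the random permutation found there, with the eigenvalues $\mu_j(\psi)$ in the role of the Gaussian decorations.

\begin{remark}
We do not treat the window $1\ll m_L-a_L\ll\log L$ between Theorems~\ref{t:stat} and~\ref{t:top}, and we do not claim that the rate $\fd$ is optimal. Our method relies on the growth of the variance of the field, and it gives no information on i.i.d.\ potentials.
\end{remark}

\subsection{Strategy of proof and structure of the article}

An eigenfunction with energy $E$ can only propagate through sites where the potential is close to $E$. These sites cannot be dismissed as sparse. Their density near the centre of the spectrum is of order $(\log L)^{-1/2}$, and sites where the field is atypically close to $0$ form macroscopic crossings~\cite{GNQ24}.

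Section~\ref{s:barrier} contains the main geometric step. The average of the field at distance $r$ from a point behaves like a random walk in the variable $\log r$. We show that when this average differs from $E$ by a large multiple of $\sqrt{\log r}$, the point is enclosed by a forbidden region of width $e^{\sqrt{\log r}}$. We first find a circuit of width one, by an exploration argument in the spirit of~\cite{BLM87,DL18}; a sharper statement of this kind is~\cite[Prop.~2.1]{DGS21}. We then thicken it. If this were impossible, high and low sites would be interlaced near some point, and a dipole built on them would have bounded variance and too large a value.

The width $e^{\sqrt{\log r}}$ exceeds every power of $\log r$, so tunnelling through the barrier is smaller than any resonance allowed by the Minami estimate. This gives Theorem~\ref{t:inf} in Section~\ref{s:inf}. That high barriers force localisation is a classical idea~\cite{SS89,KMP90,GJMS93}, and our use of level spacings follows~\cite{KM06,EK16}.

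In Section~\ref{s:meso} we prove a Wegner estimate of the correct order $K_L$, compute the density of states in windows of order one, and localise the eigenfunctions in mesoscopic boxes. Section~\ref{s:macro} passes to windows of size $1/K_L$. The point there is that, in two dimensions, shifting the field by a constant on a box has bounded cost whatever the size of the box. Each box thus has an independent random shift with a smooth density, and these shifts produce the Poisson limit. The splitting into boxes is as in~\cite{Mi96,CLvZ25}. Theorem~\ref{t:top} needs no barriers and is proved last.

\subsection{Notation and basic estimates}

Paths are nearest-neighbour paths. We write $\partial U$ for the set of endpoints of the edges that have exactly one endpoint in $U$, and $\|\cdot\|$ for the $\ell^2$-norm. The operator $\kappa\Delta+V$ on $\Lambda$ with Dirichlet boundary conditions is $\cH_{\Lambda,V}$, and its eigenfunctions are extended by $0$. The smallest distance between two of its eigenvalues, counted with multiplicity, is $\gap(\cH_{\Lambda,V})$. For a signed measure $\mu$ we put $\xi(\mu)=\sum_x\mu(x)\xi(x)$. Constants $c,C$ may depend on $\kappa$ and on the sequence $(a_L)$.

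We recall some facts from~\cite{LL10,Bi20}. We have $\fa(x)=g\log(1+|x|)+O(1)$, and $|\fa(x)-\fa(y)|\le C/(1+|x|)$ for $x\sim y$. If $\Pi^\Lambda(x,\cdot)$ is the exit law from $\Lambda$, then
\begin{equation}\label{e:green}
G^\Lambda(x,y)+\fa(x-y)=\sum_z\Pi^\Lambda(x,z)\fa(z-y)\;.
\end{equation}
The left-hand side is symmetric. Hence, if $\Lambda$ is a box of side $n$, then on the sites at distance at least $\eps n$ from $\Lambda^c$,
\begin{equation}\label{e:bulk}
G^\Lambda(x,y)+\fa(x-y)\ \text{ is }g\log n+O_\eps(1)\text{ and is }O_\eps(1/n)\text{-Lipschitz in each variable.}
\end{equation}
Set $\fh^\Lambda(x)=\zeta(\Pi^\Lambda(x,\cdot))$ and $\xi^\Lambda=\zeta-\fh^\Lambda$. For finitely supported $\mu$ of total mass $0$, \eqref{e:green} gives
\begin{equation}\label{e:GM}
\cov(\xi^\Lambda(x),\zeta(\mu))=\sum_yG^\Lambda(x,y)\mu(y)\;.
\end{equation}
So $\xi^\Lambda$ is a DGFF in $\Lambda$, independent of the increments of $\fh^\Lambda$, and for such $\mu$
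\begin{equation}\label{e:energy}
\var\xi^\Lambda(\mu)\le\var\zeta(\mu)=-\sum_{x,y}\mu(x)\mu(y)\fa(x-y)\;.
\end{equation}
Given all other values, a DGFF at a site of $\Lambda$ is Gaussian with variance $1$. Since $G^\Lambda\ge\frac12\mathrm{Id}$, on $\Lambda$ it is also the sum of a field $\omega$ of i.i.d.\ $N(0,\frac12)$ variables and of an independent centred Gaussian field.

Let $H$ be a real symmetric $n\times n$ matrix. We use spectral averaging~\cite{AW15},
\begin{equation}\label{e:SA}
\int_\R\langle\delta_x,F(H+v\1_{\{x\}})\delta_x\rangle\dd v=\int_\R F(u)\dd u\qquad(F\ge0\text{ Borel})\;,
\end{equation}
and Minami's estimate~\cite{Mi96,GV07,CGK09}: the number $n_I$ of eigenvalues of $H+\omega$ in an interval $I$ satisfies, for a universal $C$,
\begin{equation}\label{e:minami}
\E[n_I(n_I-1)]\le Cn^2|I|^2\;.
\end{equation}

\begin{lemma}\label{l:gap}
Let $V$ be $\zeta$, or a DGFF in a set containing $\Lambda$, and let $n=\#\Lambda$. Then $\P(\gap(\cH_{\Lambda,V})\le n^{-5})\le C/n$.
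\end{lemma}

\begin{proof}
Up to an additive constant, which does not affect the gap, the operator is $H+\omega$ with $H$ independent of $\omega$. Condition on $H$. With probability $1-O(1/n)$ we have $\max|\omega|\le n$, and the spectrum is then within distance $n$ of that of $H$. Cover this region by $Cn^7$ intervals of length $2n^{-5}$, so that any two of its points at distance at most $n^{-5}$ share an interval. Now apply \eqref{e:minami} to each interval.
\end{proof}

\section{Barriers in the Gaussian free field}\label{s:barrier}

\noindent This section concerns the field alone. We set $h_r=\sqrt{\log r}$ and $w_r=\lfloor e^{h_r}\rfloor$.

\begin{definition}\label{d:barrier}
A \emph{barrier} for a potential $V$ around $x$, of scale $r\in\mathbb N$ and height $h$, is a set $U$ with $B_r(x)\subset U\subset B_{2r}(x)$ such that $|V|\ge h$ at every site within distance $w_r$ of $\partial U$. We say that $V$ is \emph{$(s,b)$-confining} around $x$ if it has a barrier of height $bh_r$ at some scale $r\in[\exp((\log s)^{3/4}),\,s/3]$.
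\end{definition}

For large $r$, a barrier only involves the values of $V$ in $B_{3r}(x)\setminus B_{r/2}(x)$.

\begin{theorem}\label{t:barrier}
Uniformly in $|t|\le2\alpha$, the probability that $\zeta-t\fa$ is $(s,2)$-confining around $0$ for every $s\ge\rho$ tends to $1$ as $\rho\to\infty$.
\end{theorem}

In the next two lemmas, $r$ is a large integer and $\xi$ is the DGFF in $B_{4r}$. A set is $*$-connected if it is connected by steps of $\ell^\infty$-length one.

\subsection{Thin circuits}

\begin{lemma}\label{l:thin}
There is $C_1$ such that, with probability at least $1-r^{-2}$, there is a $*$-connected set $\Gamma\subset B_{2r}\setminus B_r$ which meets every path from $B_r$ to $B_{2r}^c$ and on which $\xi\ge-C_1h_r$.
\end{lemma}

\begin{proof}
Call a site \emph{low} if $\xi<-C_1h_r$ there, and let $S=\{|x|=r+1\}$. We first show that low paths from $S$ to $\{|x|=2r\}$ are unlikely. Let $\mathcal C$ be the union of the connected components of low sites of $B_{2r}$ that meet $S$. Let $\cK$ consist of $S$, of $\mathcal C$ and of the neighbours of $\mathcal C$ in $B_{2r}$. For each set $A$, the event $\{\cK=A\}$ is determined by $\xi|_A$.

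Let $\mu$ be the uniform probability on $\{|x|=3r\}$. By \eqref{e:bulk}, $\var\xi(\mu)\le C$. For $A\subset B_{2r}$, let $\mu_A(z)$ be the probability that the walk started from $\mu$ first enters $A$ at $z$, before leaving $B_{4r}$. By the Markov property, $\xi(\mu_\cK)$ is the conditional expectation of $\xi(\mu)$ given $\cK$ and $\xi|_\cK$. By Jensen's inequality it has Gaussian tails, uniformly in $r$ and $C_1$.

Since $\cK\supset S$, we have $\mu_\cK\le\mu_S$ on $S$. Thus the contribution of $S$ to $\xi(\mu_\cK)$ is at most
\[
Y=\sum_{z\in S}\mu_S(z)\xi(z)^+=\max_{A\subset S}\xi(\1_A\mu_S)\;.
\]
The covariance of $\xi$ is non-negative, so $\var\xi(\1_A\mu_S)\le\var\xi(\mu_S)\le\var\xi(\mu)\le C$. Moreover $\E Y\le Ch_r$, and the Borell--TIS inequality applies to $Y$. The increments of $\xi$ along edges have bounded variance by \eqref{e:energy}. Altogether there is $C_0$, independent of $C_1$, such that with probability at least $1-r^{-2}$,
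\[
\xi(\mu_\cK)\ge-C_0h_r\;,\qquad Y\le C_0h_r\;,\qquad\max_{x\sim y}|\xi(x)-\xi(y)|\le C_0h_r\;.
\]

Work on this event. Then $\xi\le-(C_1-C_0)h_r$ on $\cK\setminus S$. Suppose that a low path joins $S$ to $\{|x|=2r\}$. By the invariance principle, with probability at least $c>0$ the walk started from $\mu$ closes a loop around the origin inside $\{5r/4\le|x|\le7r/4\}$ before it hits $S$ or leaves $B_{4r}$. Such a loop meets the low path, so $\mu_\cK(\cK\setminus S)\ge c$. We obtain $-C_0\le C_0-c(C_1-C_0)$, which is false if $C_1$ is large. Hence there is no such path.

Let $\mathcal A$ be the union of $B_r$ and of the components of low sites that contain a neighbour of $B_r$. This set is connected and contained in $B_{2r-1}$, and no site outside $\mathcal A$ and adjacent to it is low. Let $\Gamma$ be the set of these adjacent sites that are joined to infinity off $\mathcal A$. It is $*$-connected~\cite{Ti13} and has the required properties.
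\end{proof}

\subsection{Thickening}

\begin{lemma}\label{l:thick}
There is $C_2$ such that, with probability at least $1-2r^{-2}$, there is a set $U$ with $B_r\subset U\subset B_{2r}$ and $\xi\ge-C_2h_r$ at every site within distance $w_r$ of $\partial U$. The same holds for $-\xi$.
\end{lemma}

\begin{proof}
Put $w=w_r+1$ and $J=\lceil h_r\rceil$. Call $(z,x_1,\dots,x_J,y_1,\dots,y_J)$ \emph{admissible} if $z\in B_{2r}$ and, for all $i$,
\[
|x_i-z|=4iw\;,\qquad\big||y_i-z|-4iw\big|\le w\;.
\]
The number of admissible tuples is at most $Cr^2(CJw)^{4J}\le r^C$. For such a tuple let $\mu=J^{-1}\sum_i(\delta_{x_i}-\delta_{y_i})$. We have $|x_i-y_j|\le10Jw$, while $|x_i-x_j|$ and $|y_i-y_j|$ are at least $|i-j|w$. By \eqref{e:energy},
\begin{align*}
\var\xi(\mu)&\le\frac1{J^2}\sum_{i,j}\big(2\fa(x_i-y_j)-\fa(x_i-x_j)-\fa(y_i-y_j)\big)\\
&\le\frac{2g}J\log(Jw)+\frac{2g}{J^2}\sum_{i\ne j}\log\frac J{|i-j|}+C\ \le\ C\;,
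\end{align*}
because $\log w\le J+1$. A union bound gives $C'$ such that, with probability at least $1-r^{-2}$, we have $\xi(\mu)\le C'h_r$ for all admissible tuples. We work on this event and on that of Lemma~\ref{l:thin}, and take $C_2=C_1+C'$.

Let $\mathcal L$ be the set of sites within distance $w$ of $\{\xi<-C_2h_r\}$. Let $U$ be the set of sites that can be reached from $B_r$ by a path contained in $B_r\cup\mathcal L$. A neighbour of $U$ outside $U$ is not in $\mathcal L$. Therefore $\xi\ge-C_2h_r$ within distance $w_r$ of $\partial U$, and it remains to show that $U\subset B_{2r}$.

If not, some path from $B_r$ to $B_{2r}^c$ has all its sites but the first in $\mathcal L\setminus B_r$. It meets $\Gamma$ at a site $z$. Both $\Gamma$ and the path deprived of its first site are $*$-connected, contain $z$ and have diameter at least $r$. Since $4Jw\le r/2$, both meet each of the spheres $\{|x-z|=4iw\}$, $1\le i\le J$. This yields an admissible tuple with $x_i\in\Gamma$ and $\xi(y_i)<-C_2h_r$. Then $\xi(\mu)>(C_2-C_1)h_r=C'h_r$, a contradiction.
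\end{proof}

\subsection{Proof of Theorem~\ref{t:barrier}}

Write $\zeta=\xi^r+\fh^r$ for the decomposition in $\Lambda=B_{4r}$, and set $\Xi_r=\fh^r(0)=-\xi^r(0)$. For $y\in B_{3r}$, \eqref{e:bulk} gives
\[
\var(\fh^r(y)-\Xi_r)=2\fa(y)-\var(\xi^r(y)-\xi^r(0))\le C\;.
\]
So, with probability at least $1-r^{-2}$,
\[
\big|\zeta-t\fa-\xi^r-(\Xi_r-tg\log r)\big|\le Ch_r\qquad\text{on }B_{3r}\setminus B_{r/2}\;.
\]
Apply Lemma~\ref{l:thick} to $\xi^r$ and to $-\xi^r$. We find $C_3$ such that, outside an event of probability $5r^{-2}$, the inequality
\begin{equation}\label{e:offset}
|\Xi_r-tg\log r|\ge C_3h_r
\end{equation}
implies that $\zeta-t\fa$ has a barrier of scale $r$ and height $2h_r$.

By \eqref{e:GM}, $\cov(\Xi_r,\Xi_{r'})=G^{B_{4r}}(0,0)=g\log r+O(1)$ for $r\le r'$. Hence $\Xi$ has independent Gaussian increments. Let $r_i=2^{2^i}$. The increment from $r_{i-1}$ to $r_i$ has variance $\frac g2h_{r_i}^2+O(1)$. So, for large $i$ and whatever the past, \eqref{e:offset} holds at $r_i$ with conditional probability at least some $p>0$ that does not depend on $t$. The probability that there is no barrier of height $2h_{r_i}$ at any scale $r_i$ with $4j/5\le i<j$ is thus at most
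\[
(1-p)^{j/5-1}+\sum_{i\ge4j/5}5r_i^{-2}\;,
\]
which is summable in $j$. If $j$ is large and $r_j\le s<r_{j+1}$, all these scales belong to $[\exp((\log s)^{3/4}),s/3]$. \qed

\section{The eigenproblem in infinite volume}\label{s:inf}

\noindent We first record what a barrier does to eigenfunctions. These statements are deterministic and will be used again in finite volume.

\subsection{Eigenfunctions near a barrier}

Let $\Lambda$ be finite, and let $P$ be the transition operator of the simple random walk on $\Z^2$. The next lemma is a variant of~\cite[Lemma~4.2]{BK16}.

\begin{lemma}\label{l:apriori}
Let $(E,\varphi)$ be an eigenpair of $\cH_{\Lambda,V}$, and let $\cR\supset\{x\in\Lambda:|V(x)-E|<12\kappa\}$. Then
\begin{equation}\label{e:agmon}
\varphi^2\le\sum_{n\ge0}4^{-n}P^n(\1_\cR\varphi^2)\;,\qquad\text{and so}\qquad\|\1_\cR\varphi\|^2\ge\tfrac34\|\varphi\|^2\;.
\end{equation}
If $(E_k,\varphi_k)$ are orthonormal eigenpairs, $w\in\mathbb N$, and $|V-E_k|\ge12\kappa$ on $\Lambda\cap B_w(z)$ for all $k$, then
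\begin{equation}\label{e:deep}
\sum_k\varphi_k(z)^2\le4^{-w}\;.
\end{equation}
\end{lemma}

\begin{proof}
On $\Lambda$ we have $(V-4\kappa-E)\varphi=-4\kappa P\varphi$. Hence $|\varphi|\le\frac12P|\varphi|$ outside $\cR$, and $\varphi^2\le\frac14P\varphi^2+\1_\cR\varphi^2$ everywhere. Iterating gives \eqref{e:agmon}. For \eqref{e:deep}, take $\cR=B_w(z)^c$, so that only the terms $n>w$ remain at $z$, and use $\sum_k\varphi_k^2\le1$.
\end{proof}

\begin{lemma}\label{l:cut}
Let $(E,\varphi)$ be an eigenpair of $\cH_{\Lambda,V}$, and let $A,A'$ be disjoint subsets of $B\subset\Lambda$. Suppose that $W$ contains the endpoints of all edges of $\Lambda$ that leave $A$ or $A'$. Then
\begin{align}
\|(\cH_{B,V}-E)\1_A\varphi\|&\le4\kappa\|\1_W\varphi\|\;,\label{e:quasi}\\
\min\big(\|\1_A\varphi\|,\|\1_{A'}\varphi\|\big)&\le\frac{12\kappa\,\|\1_W\varphi\|}{\gap(\cH_{B,V})}\;.\label{e:split}
\end{align}
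\end{lemma}

\begin{proof}
On $\Lambda$ we have $(\cH_{\Lambda,V}-E)\1_A\varphi=\kappa[\Delta,\1_A]\varphi$. The commutator has norm at most $4$ and only involves edges that leave $A$. Restricting to $B$ gives \eqref{e:quasi}.

Let $\gamma$ be the gap, and let $\mathsf P$ be the spectral projection of $\cH_{B,V}$ on $(E-\gamma/2,E+\gamma/2)$. It has rank at most one. Put $f=\1_A\varphi$, $f'=\1_{A'}\varphi$ and $e=8\kappa\|\1_W\varphi\|/\gamma$. By \eqref{e:quasi}, both $(1-\mathsf P)f$ and $(1-\mathsf P)f'$ have norm at most $e$. As $f\perp f'$,
\[
\|\mathsf Pf\|\,\|\mathsf Pf'\|=|\langle\mathsf Pf,\mathsf Pf'\rangle|=|\langle(1-\mathsf P)f,(1-\mathsf P)f'\rangle|\le e^2\;.
\]
So one of $f,f'$ has norm at most $\sqrt2\,e$.
\end{proof}

Barriers will be used in pairs. For a large integer $s$, put $s'=\exp((\log s)^{4/3})$. Suppose that $V$ is $(s,b)$-confining and $(s',b)$-confining around $x$, with barriers $U,U'$ of scales $r,r'$. Then $3r\le s\le r'\le s'/3$, and therefore
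\begin{equation}\label{e:pair}
\begin{gathered}
x\in U\subset U'\;,\qquad\{y:|y-x|=s\}\subset U'\setminus U\;,\qquad U'\cup W\subset B_{s'}(x)\;,\\
|V|\ge bh_r\ \text{ within distance $w_r$ of }W=\partial U\cup\partial U'\;,\qquad h_r\ge(\log s)^{3/8}\;.
\end{gathered}
\end{equation}
Since $3/8>1/3$, for any $c,C>0$ and all large $s$,
\begin{equation}\label{e:num}
C(s')^{C}\,2^{-\exp(ch_r)}\le\fd(2s)\;.
\end{equation}

\subsection{Proof of Theorem~\ref{t:inf}}

Almost surely, there are $\rho,C_*<\infty$ such that:
\begin{itemize}
\item $\zeta$ is $(s,2)$-confining around $0$ for all $s\ge\rho$, by Theorem~\ref{t:barrier};
\item $\gap(\cH_{B_n,\zeta})\ge(2n+1)^{-10}$ for all integers $n\ge\rho$, by Lemma~\ref{l:gap} and Borel--Cantelli;
\item $|\zeta(z)|\le C_*\log(2+|z|)$ for all $z$, by a union bound.
\end{itemize}
Fix such a realisation and a site $x$. Let $s=|y|$ be large, and take $U,U',W$ as in \eqref{e:pair}, around $0$. Then $x\in U$ and $y\in U'\setminus U$. For $n\ge s'$, let $(E_k,\varphi_k)$ be an orthonormal eigenbasis of $\cH_{B_n,\zeta}$.

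Consider first the indices with $|E_k|\le h_r$. For these, $|\zeta-E_k|\ge h_r\ge12\kappa$ within distance $w_r$ of $W$. So \eqref{e:deep} gives $\sum_k\|\1_W\varphi_k\|^2\le C(s')^24^{-w_r}$. By \eqref{e:split} with $A=U$, $A'=U'\setminus U$ and $B=B_{s'}$,
\[
|\varphi_k(x)\varphi_k(y)|\le C(s')^{10}\|\1_W\varphi_k\|\big(|\varphi_k(x)|+|\varphi_k(y)|\big)\;.
\]
By Cauchy--Schwarz, the sum over these indices is at most $C(s')^{11}2^{-w_r}$.

Consider next the indices with $|E_k|>h_r$. There is $c>0$, depending on $C_*$, such that $|\zeta|\le h_r/2$ on $B_w(x)$ for $w=\lfloor e^{ch_r}\rfloor$. By \eqref{e:deep} at $x$ and Cauchy--Schwarz, these indices contribute at most $2^{-w}$. In view of \eqref{e:num},
\[
\sum_k|\varphi_k(x)\varphi_k(y)|\le2\,\fd(2|y|)\qquad\text{for all large }|y|\text{ and all }n\ge s'\;.
\]
Finitely supported functions form a core for $\cH$, so $\cH_{B_n,\zeta}\to\cH$ in the strong resolvent sense. Thus \eqref{e:corr} holds for continuous $F$. This bounds the total variation of the spectral measure of the pair $(\delta_x,\delta_y)$, so \eqref{e:corr} holds for all Borel $F$.

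The moment bound follows. Each orbit $\{e^{-i\tau\cH}\delta_x:\tau\in\R\}$ is precompact, so the spectrum is pure point by the RAGE theorem~\cite{AW15}. Let $E$ be an eigenvalue. The vectors $\1_{\{E\}}(\cH)\delta_x$ span a dense subspace of the eigenspace, and they decay by \eqref{e:corr}. If the eigenspace had dimension at least two, it would contain two orthonormal functions that decay faster than any power. For large $n$, their restrictions to $B_n$ would span a plane on which $\|(\cH_{B_n,\zeta}-E)f\|\le n^{-20}\|f\|$. This contradicts the bound on the gap. So $E$ is simple and its eigenfunction decays as claimed. \qed

\section{The mesoscopic eigenproblem}\label{s:meso}

\noindent From now on $(a_L)$ is an energy of type $t\in[0,\alpha)$, and $G=G^{Q_L}$. For a deterministic set $\Lambda\subset Q_L$ and a Borel function $F\ge0$ supported in $[-3,3]$, put
\[
F^\Lambda(x)=\langle\delta_x,F(\cH_{\Lambda,\xi_L}-a_L)\delta_x\rangle\quad(x\in\Lambda)\;,\qquad F^\Lambda(x)=0\quad(x\notin\Lambda)\;.
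\]
We set $b_0=12\kappa+3$ and call $\cR=\{x\in Q_L:|\xi_L(x)-a_L|\le b_0\}$ the set of \emph{resonant} sites. Lemma~\ref{l:apriori} applies with this set to every eigenvalue within distance $3$ of $a_L$.

\subsection{A sharp Wegner estimate}

We have $1\le G(x,x)\le g\log L+C$ on $Q_L$, and $G(x,x)\ge c\log L$ outside the $O(L^{3/2})$ sites that are within distance $\sqrt L$ of $Q_L^c$. From the Gaussian density we deduce that, for every $b>0$ and $S\subset Q_L$,
\begin{equation}\label{e:count}
\sum_{x\in S}\P(|\xi_L(x)-a_L|\le b)\le C_bK_L\Big(\frac{\#S}{L^2}+L^{-1/3}\Big)\;.
\end{equation}

\begin{lemma}\label{l:wegner}
If the event $\mathcal B$ is determined by $(\xi_L(y))_{y\ne x}$, then
\begin{equation}\label{e:W1}
\E\big[F^\Lambda(x)\1_\cR(x)\1_{\mathcal B}\big]\le C\|F\|_{L^1}\,\P\big(|\xi_L(x)-a_L|\le b_0+1\,;\,\mathcal B\big)\;.
\end{equation}
Moreover, for $S\subset Q_L$ and $b\ge6$,
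\begin{align}
\E\sum_{x\in S}F^\Lambda(x)&\le C\|F\|_{L^1}K_L\Big(\frac{\#S}{L^2}+L^{-1/3}\Big)\;,\label{e:W2}\\
\E\sum_xF^\Lambda(x)\1_{\{|\xi_L(x)-a_L|>b\}}&\le C\|F\|_{L^1}K_L\,b^{-2}\;.\label{e:W3}
\end{align}
\end{lemma}

\begin{proof}
Given the other values, $\xi_L(x)$ has a Gaussian density $p$ of variance $1$. It satisfies $p(v)\le C\int_{v-1}^{v+1}p$ for all $v$, and \eqref{e:W1} follows from \eqref{e:SA}. By \eqref{e:agmon}, $F^\Lambda\le\sum_n4^{-n}P^n(\1_\cR F^\Lambda)$. Since $P^n$ is an average of translations, \eqref{e:W1} and \eqref{e:count} give \eqref{e:W2}. Finally, a normalised eigenpair satisfies $\|(\xi_L-E)\varphi\|=\kappa\|\Delta\varphi\|\le8\kappa$. If $|E-a_L|\le3$, the mass of $\varphi^2$ on $\{|\xi_L-a_L|>b\}$ is therefore at most $Cb^{-2}$. Together with \eqref{e:W2} this gives \eqref{e:W3}.
\end{proof}

\subsection{The density of states}

For $F\in C_0(\R)$ there is a sequence $\eta_F(m)\to0$ such that, for all potentials $V$ and all $\Lambda\supset B_m(x)$, finite or not,
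\begin{equation}\label{e:local}
\big|\langle\delta_x,F(\cH_{\Lambda,V})\delta_x\rangle-\langle\delta_x,F(\cH_{B_m(x),V})\delta_x\rangle\big|\le\eta_F(m)\;.
\end{equation}
Indeed, for $F(u)=(u-z)^{-1}$ with $|\mathrm{Im}\,z|>8\kappa$, the Neumann series in the hopping term converge geometrically and their first $m$ terms agree. Such functions span a dense subspace of $C_0(\R)$.

\begin{proposition}\label{p:dos}
Let $f\in C(\overline D)$, and let $F\ge0$ be continuous and supported in $[-3,3]$. Then, in law,
\[
\cN_L(f,F):=\frac1{K_L}\sum_{x\in Q_L}f(x/L)F^{Q_L}(x)\longrightarrow c_\kappa(t)Z_t(f)\int F(u)e^{-tu}\dd u\;.
\]
\end{proposition}

\begin{proof}
Let $\chi_b$ be continuous, with $\1_{[-b,b]}\le\chi_b\le\1_{[-b-1,b+1]}$, and put
\[
\Phi(u,\psi)=\chi_b(u)\langle\delta_0,F(\cH_{B_m,u-\psi})\delta_0\rangle\;.
\]
By \eqref{e:W3}, \eqref{e:local} and \eqref{e:count}, $\cN_L(f,F)$ differs from the left-hand side of \eqref{e:BL} by at most $Cb^{-2}+C_b\eta_F(m)+o(1)$ in $L^1(\P)$. The sites within distance $m$ of $Q_L^c$ account for the last term. We let $L$, then $m$, then $b$ go to infinity. With $H=\kappa\Delta-\zeta-t\fa$ on $\Z^2$, the integral in \eqref{e:BL} converges to
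\[
\int\E\langle\delta_0,F(H+u)\delta_0\rangle e^{-tu}\dd u=\E\langle\delta_0,e^{tH}\delta_0\rangle\int F(u)e^{-tu}\dd u\;.
\]
The potential of $H$ grows at most logarithmically, so the Feynman--Kac formula applies~\cite{Ko16}:
\[
\langle\delta_0,e^{tH}\delta_0\rangle=\mathbf E\Big[\exp\Big(-\int_0^t\zeta(X_s)\dd s-t\int_0^t\fa(X_s)\dd s\Big)\1_{\{X_t=0\}}\Big]\;.
\]
Given $X$, the first integral is centred Gaussian with variance $2t\int_0^t\fa(X_s)\dd s-\int_0^t\!\int_0^t\fa(X_s-X_{s'})\dd s\dd s'$. Averaging over $\zeta$ yields \eqref{e:c}.
\end{proof}

\subsection{Localisation in mesoscopic boxes}\label{s:split}

Fix $\delta\in(0,1/4)$ and $M\ge1$, and set
\[
I_L=\Big[a_L-\frac M{K_L},a_L+\frac M{K_L}\Big]\;,\qquad R=\big\lfloor e^{(\log L)^{1/4}}\big\rfloor\;,\qquad R'=e^{(\log R)^{3/4}}\;,\qquad N=R^2\;.
\]
Let $(o_j)$ be the points of $(2N+1)\Z^2$ with $B_N(o_j)\subset Q_L$. Define the \emph{cores} $T_j=B_{(1-\delta)N}(o_j)$ and their union $U_L$. The cores are not adjacent, so $\cH_{U_L,\xi_L}$ is the direct sum of the operators $\cH_{T_j,\xi_L}$. Let $S_L$ be the set of sites of $Q_L$ within distance $2R$ of $U_L^c$ or within distance $\delta L$ of $Q_L^c$. For large $L$ we have $\#S_L\le C\delta L^2$.

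\begin{proposition}\label{p:loc}
Let $\Lambda$ be $Q_L$ or $U_L$. For all large enough integers $\rho$, and then all large $L$, the following holds with probability at least $1-CM\delta$, where $C$ does not depend on $M$ or $\delta$. We have $\gap(\cH_{\Lambda,\xi_L})\ge L^{-10}$, and for every normalised eigenfunction $\varphi$ with eigenvalue in $I_L$ there is $x\in Q_L\setminus S_L$ such that
\begin{equation}\label{e:loc}
|\varphi(y)|\le\fd(2|y-x|)\quad\text{for }\rho\le|y-x|\le R'\;,\qquad\|\1_{B_{R'}(x)^c}\varphi\|\le L^{-80}\;.
\end{equation}
\end{proposition}

Call a site $x\in Q_L\setminus S_L$ \emph{good} if
\begin{enumerate}[label=(\alph*)]
\item $\xi_L-a_L$ is $(s,1)$-confining around $x$ for every $s\in[\rho,R]$;
\item for every integer $n\in[\rho,R]$, the spectrum of $\cH_{B_n(x)\setminus\{x\},\xi_L}$ is at distance at least $n^{-4}$ from $a_L$.
\end{enumerate}
This event does not involve $\xi_L(x)$.

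\begin{lemma}\label{l:good}
As $L\to\infty$ and then $\rho\to\infty$, $\P(x\text{ is good}\mid\xi_L(x)=v)\to1$, uniformly in $x\in Q_L\setminus S_L$ and $|v-a_L|\le b_0+1$.
\end{lemma}

\begin{proof}
The conditional density of each $\xi_L(y)$, $y\ne x$, given all other values is at most $1$. By \eqref{e:SA}, condition (b) fails with conditional probability at most $\sum_{n\ge\rho}2n^{-4}\#B_n\le C/\rho$.

We turn to (a). The conditioned field has the law of $\xi_L+(v-\xi_L(x))G(x,\cdot)/G(x,x)$. By \eqref{e:bulk}, on $B_R(x)$ this field minus $v$ equals
\[
\xi_L(y)-\xi_L(x)-\frac{v-\xi_L(x)}{G(x,x)}\big(\fa(y-x)+O_\delta(R/L)\big)\;.
\]
Here $t'=v/G(x,x)$ lies in $[-2\alpha,2\alpha]$. Also $\xi_L(x)/G(x,x)$ is of order $(\log L)^{-1/2}$ in probability, while $\fa(y-x)\le C(\log L)^{1/4}$. Realise $\xi_L$ as $\zeta-\fh^{Q_L}$. By \eqref{e:bulk} again, $\var(\fh^{Q_L}(y)-\fh^{Q_L}(x))=O_\delta(R/L)$, so these increments vanish in probability, uniformly on $B_R(x)$.

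Thus, with probability tending to $1$, the conditioned field minus $a_L$ is within $b_0+2$ of $\zeta-\zeta(x)-t'\fa(\cdot-x)$ on $B_R(x)$. The field $\zeta(x+\cdot)-\zeta(x)$ has the law of $\zeta$. For large $\rho$, a perturbation of size $b_0+2$ turns the barriers of height $2h_r$ in Theorem~\ref{t:barrier} into barriers of height $h_r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:loc}]
The bound on the gap holds with probability $1-o(1)$ by Lemma~\ref{l:gap}. Let $\mathcal G$ be the set of good sites, and sum $\|\1_{\cR\setminus\mathcal G}\varphi\|^2$ over an orthonormal family of all eigenfunctions with eigenvalue in $I_L$. Apply \eqref{e:W1} with $F=\1_{[-M/K_L,M/K_L]}$. By \eqref{e:count} and Lemma~\ref{l:good}, the sum has mean at most $CM\delta$ for large $\rho$ and $L$. So, with the required probability, it is at most $1/4$.

We work on these events. Let $(E,\varphi)$ be a normalised eigenpair with $E\in I_L$. By \eqref{e:agmon}, $\|\1_{\mathcal G}\varphi\|^2\ge1/2$, so there is a good site $x$ with $|\varphi(x)|\ge1/(2L)$. Note that $B_{2R}(x)\subset\Lambda$. If $\rho$ is large, $|\xi_L-E|\ge12\kappa$ on all the barriers provided by (a).

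Let $U\subset B_{R'}(x)$ be the barrier given by (a) for $s=R'$. Its width $w_r$ exceeds any power of $\log L$, so $\|\1_{\partial U}\varphi\|\le L^{-100}$ by \eqref{e:deep}. Apply \eqref{e:split} with $A=U$, $A'=\Lambda\setminus U$ and $B=\Lambda$. Since $\|\1_U\varphi\|\ge1/(2L)$, we get $\|\1_{U^c}\varphi\|\le12\kappa L^{-90}$. This proves the second bound in \eqref{e:loc}.

Let now $s=|y-x|\in[\rho,R']$, so that $s'\le R$, and take $U,U',W$ as in \eqref{e:pair}. Put $A=U'\setminus U$ and $B=B_{s'}(x)\setminus\{x\}$. By (b), and since $M/K_L\ll R^{-4}$, the distance from $E$ to the spectrum of $\cH_{B,\xi_L}$ is at least $\frac12(s')^{-4}$. Hence \eqref{e:quasi}, \eqref{e:deep} and \eqref{e:num} give
\[
|\varphi(y)|\le\|\1_A\varphi\|\le8\kappa(s')^4\|\1_W\varphi\|\le C(s')^52^{-w_r}\le\fd(2s)\;.\qedhere
\]
\end{proof}

\section{The macroscopic eigenproblem}\label{s:macro}

\noindent We first obtain the Poisson limit for the operator on $U_L$, and then transfer it to $Q_L$. The notation is that of Section~\ref{s:split}.

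\subsection{Eigenvalue statistics on $U_L$}

Let $\widehat\cP_L$ be the point process with an atom at $(o_j/L,K_L(E-a_L))$ for every $j$ and every eigenvalue $E$ of $\cH_{T_j,\xi_L}$. Fix a continuous function $\Psi\ge0$ supported in $\overline D\times[-M,M]$, and set
\[
f(x)=\int_\R\big(1-e^{-\Psi(x,u)}\big)\dd u\;.
\]

\begin{proposition}\label{p:UL}
There is $C$, depending on $\Psi$ but not on $\delta$, such that
\[
\limsup_{L\to\infty}\Big|\E e^{-\widehat\cP_L(\Psi)}-\E e^{-c_\kappa(t)Z_t(f)}\Big|\le C\delta\;.
\]
\end{proposition}

\begin{proof}
\emph{Step 1: independent shifts.} Let $\theta_j(x)=\min\{1,(N-|x-o_j|)^+/(\delta N)\}$, which equals $1$ on $T_j$. These functions are orthogonal for the form $\langle\theta,-\frac14\Delta\theta\rangle$, which is the Cameron--Martin form of $\xi_L$. They share the same energy $\sigma^{-2}$, and it lies in $[c/\delta,C/\delta]$. Therefore
\[
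\xi_L=\xi'+\sum_jY_j\theta_j\;,
\]
where the $Y_j$ are i.i.d.\ $N(0,\sigma^2)$ and independent of $\xi'$. The eigenvalues of $\cH_{T_j,\xi_L}-a_L$ are $e_{j,i}+Y_j$, where the $e_{j,i}$ are functions of $\xi'$. Let $q$ be the density of $Y_j$. For $\tilde f\in C(\overline D)$ put
\[
\widehat\cN_L(\tilde f,F)=\frac1{K_L}\sum_{j,i}\tilde f(o_j/L)F(e_{j,i}+Y_j)\;,\qquad\Theta_L(\tilde f,u)=\frac1{K_L}\sum_{j,i}\tilde f(o_j/L)\,q(u-e_{j,i})\;.
\]
Then $\E[\widehat\cN_L(\tilde f,F)\mid\xi']=\int F(u)\Theta_L(\tilde f,u)\dd u$. The Gaussian density satisfies $|q'(y)|\le C_\delta\int_{y-2}^{y+2}q$ for all $y$. So, for $|u|\le1$, \eqref{e:W2} gives
\begin{equation}\label{e:lip}
\E|\Theta_L(\tilde f,u)-\Theta_L(\tilde f,0)|\le C_\delta\|\tilde f\|_\infty|u|\,\E\widehat\cN_L(1,\1_{[-3,3]})\le C_\delta\|\tilde f\|_\infty|u|\;.
\end{equation}

\emph{Step 2: no double eigenvalues.} Let $n_j$ be the number of eigenvalues of $\cH_{T_j,\xi_L}$ in $I_L$. We claim that
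\begin{equation}\label{e:double}
\sum_j\E[n_j(n_j-1)]\longrightarrow0\;.
\end{equation}
Write $\xi_L=\xi''+\omega$ with $\omega$ i.i.d.\ and independent of $\xi''$, and let $\beta=(\log L)^{2/3}$. The event $\{\max|\omega|>\beta\}$ has probability $o(L^{-10})$, and its contribution is negligible. On its complement, $n_j\ge1$ forces $T_j$ to contain a resonant site, by \eqref{e:agmon}. Hence the event
\[
\mathcal D_j=\{\exists x\in T_j:|\xi''(x)-a_L|\le2\beta\}
\]
occurs. Since $\var\xi''(x)\le g\log L+C$ and $\#T_j=L^{o(1)}$, a Gaussian tail bound gives $\P(\mathcal D_j)\le K_LL^{-2+o(1)}$. Applying \eqref{e:minami} conditionally on $\xi''$, we get
\[
\sum_j\E[n_j(n_j-1)\1_{\mathcal D_j}]\le L^2\cdot K_LL^{-2+o(1)}\cdot L^{o(1)}K_L^{-2}=L^{o(1)}K_L^{-1}\;.
\]
This vanishes because $t<\alpha$.

\emph{Step 3: Poisson approximation.} Put $\Psi_{j,i}=\Psi(o_j/L,K_L(e_{j,i}+Y_j))$ and $\pi_j=\E[1-\exp(-\sum_i\Psi_{j,i})\mid\xi']$. By independence,
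\[
\E\big[e^{-\widehat\cP_L(\Psi)}\mid\xi'\big]=\prod_j(1-\pi_j)\;.
\]
We have $\pi_j\le\E[n_j\mid\xi']\le C_\delta M\#T_j/K_L\to0$, and $\E\sum_j\pi_j\le CM$ by \eqref{e:W2}. So the product is $\exp(-\sum_j\pi_j)+o(1)$ in $L^1(\P)$. Moreover,
\[
0\le\sum_i(1-e^{-\Psi_{j,i}})-\big(1-e^{-\sum_i\Psi_{j,i}}\big)\le n_j(n_j-1)\;.
\]
By \eqref{e:double} and then \eqref{e:lip}, we have in $L^1(\P)$
\[
\sum_j\pi_j=\int_{-M}^M\Theta_L\big(1-e^{-\Psi(\cdot,u)},u/K_L\big)\dd u+o(1)=\Theta_L(f,0)+o(1)\;.
\]
Hence $\E e^{-\widehat\cP_L(\Psi)}=\E e^{-\Theta_L(f,0)}+o(1)$.

\emph{Step 4: the intensity.} Let $\eps\in(0,1)$, and let $F\ge0$ be continuous and supported in $[-\eps,\eps]$, with integral $1$. Given $\xi'$, the variable $\widehat\cN_L(f,F)$ is a sum over $j$ of independent non-negative terms, each at most $\|f\|_\infty\|F\|_\infty\#T_j/K_L=o(1)$. Its mean is bounded, so its expected conditional variance vanishes. With \eqref{e:lip} this gives
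\[
\limsup_{L\to\infty}\E\big|\widehat\cN_L(f,F)-\Theta_L(f,0)\big|\le C_\delta\,\eps\;.
\]
Next, by uniform continuity of $f$, $\widehat\cN_L(f,F)=K_L^{-1}\sum_xf(x/L)F^{U_L}(x)+o(1)$ in $L^1(\P)$. We compare this sum with $\cN_L(f,F)$, distinguishing three kinds of sites.
\begin{itemize}
\item The sites of $S_L$ contribute at most $C\delta+o(1)$ in mean to either sum, by \eqref{e:W2}.
\item The sites with $|\xi_L(x)-a_L|>b$ contribute at most $Cb^{-2}$, by \eqref{e:W3}.
\item At the other sites, $|F^{U_L}(x)-F^{Q_L}(x)|\le2\eta_F(R)\to0$ by \eqref{e:local}. Their expected number is at most $C_bK_L$.
\end{itemize}
Letting $b\to\infty$, we get $\limsup_L\E|\widehat\cN_L(f,F)-\cN_L(f,F)|\le C\delta$, where $C$ does not depend on $F$. By Proposition~\ref{p:dos},
\[
\limsup_{L\to\infty}\Big|\E e^{-\Theta_L(f,0)}-\E\exp\Big(-c_\kappa(t)Z_t(f)\int F(u)e^{-tu}\dd u\Big)\Big|\le C\delta+C_\delta\,\eps\;.
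\]
It remains to let $\eps\to0$.
\end{proof}

\subsection{Proof of Theorems~\ref{t:stat} and~\ref{t:loc}}

We begin with Theorem~\ref{t:loc}. Take $\delta$ so small that $CM\delta<\eps$, and apply Proposition~\ref{p:loc} with $\Lambda=Q_L$ and $\rho$ large. By \eqref{e:loc}, at least half of the mass of $\varphi_{k,L}^2$ lies in $B_\rho(x)$. So $\max|\varphi_{k,L}|\ge c/\rho$, which exceeds $\fd(2\rho)+L^{-80}$, and therefore $|x_{k,L}-x|<\rho$. If $|y-x_{k,L}|\ge2\rho$, then $|y-x|\ge\rho$ and $2|y-x|\ge|y-x_{k,L}|$. The theorem follows, with $2\rho$ in place of $\rho$.

For Theorem~\ref{t:stat}, work on the events of Proposition~\ref{p:loc} for both $Q_L$ and $U_L$. Let $(E,\varphi)$ be a normalised eigenpair of one of the two operators, with $E\in I_L$, and let $x$ be as in \eqref{e:loc}. Since $B_{2R}(x)\subset U_L$, the two operators act in the same way on $\1_{B_R(x)}\varphi$. By \eqref{e:quasi} and \eqref{e:loc}, this function solves the eigenvalue equation of either operator up to an error $4\kappa L^{-80}$. Hence the other operator has an eigenvalue within $L^{-70}$ of $E$. Both gaps are at least $L^{-10}$, so this eigenvalue is unique, and its eigenfunction is within $L^{-60}$ of $\pm\varphi$.

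We have thus matched, one to one, all the eigenvalues in $I_L$ of either operator with eigenvalues of the other. If $\lambda_{k,L}$ is matched with an eigenvalue of $\cH_{T_j,\xi_L}$, then $|\varphi_{k,L}|\le L^{-60}$ outside $T_j$, and so $x_{k,L}\in T_j$. Matched atoms of $\cP_L$ and $\widehat\cP_L$ are therefore at distance at most $N/L+K_LL^{-70}=o(1)$. The number of eigenvalues in $I_L$ has bounded mean by \eqref{e:W2}, and $\Psi$ is uniformly continuous. It follows that
\[
\limsup_{L\to\infty}\big|\E e^{-\cP_L(\Psi)}-\E e^{-\widehat\cP_L(\Psi)}\big|\le CM\delta\;.
\]
The process $\cP_L$ does not depend on $\delta$. Using Proposition~\ref{p:UL} and letting $\delta\to0$, we conclude that $\E e^{-\cP_L(\Psi)}\to\E e^{-c_\kappa(t)Z_t(f)}$. This is the Laplace functional of the announced limit. \qed

\subsection{Proof of Theorem~\ref{t:top}}

Put $V_L=\xi_L-m_L$. For $M\in\mathbb N$, let $\rho_L(M)$ be the smallest integer $r$ such that
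\[
\{x\in Q_L:V_L(x)\ge-M\}\subset\bigcup_{i\le r}B_r(y_{i,L})\;.
\]
These variables are tight in $L$. Indeed, outside the event of Proposition~\ref{p:input}(iii), let $x$ satisfy $V_L(x)\ge-M$. The maximiser of $\xi_L$ in $B_{L/r}(x)$ then lies in $B_r(x)$, so it is one of the $y_{i,L}$. The number of indices with $V_L(y_{i,L})\ge-M$ is tight by Proposition~\ref{p:input}(ii).

It suffices to argue along subsequences. By Skorokhod's theorem we may assume that the convergence in Proposition~\ref{p:input}(ii) is almost sure, and that $\sup_L\rho_L(M)<\infty$ for every $M$. Then $V_L(y_{i,L}+\cdot)\to u_i-\psi_i$ pointwise. The points $y_{i,L}$ move away from each other. They also move away from $Q_L^c$, where $V_L=-m_L$. Let
\[
\cH_\infty=\bigoplus_{i\ge1}(\kappa\Delta+u_i-\psi_i)\;,
\]
whose ordered eigenvalues are the $p_k$. Approximate its first $k$ eigenvectors by finitely supported vectors and transplant these around the points $y_{i,L}$. The min-max principle gives $\liminf_L(\lambda_{k,L}-m_L)\ge p_k$.

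Fix $k$. The numbers $\lambda_{l,L}-m_L$, $l\le k$, are bounded above by $\max V_L$, and they are eventually larger than $-M+12\kappa$ for some $M$. By \eqref{e:agmon},
\[
\varphi_{l,L}(x)^2\le\tfrac43\cdot4^{-\dist(x,\{V_L\ge-M\})}\;.
\]
With $n=\sup_L\rho_L(M)$, the vectors
\[
\widetilde\varphi_{l,L}=\big(\1_{B_{\sqrt L/5}}\,\varphi_{l,L}(y_{i,L}+\cdot)\big)_{i\le n}\in\bigoplus_{i\le n}\ell^2(\Z^2)
\]
therefore form a precompact family, and they carry all but $o(1)$ of the mass of $\varphi_{l,L}^2$. The eigenvalue equation passes to pointwise limits. So any limit point of $(\lambda_{l,L}-m_L,\widetilde\varphi_{l,L})_{l\le k}$ consists of $k$ orthonormal eigenpairs of $\cH_\infty$. This gives $\limsup_L(\lambda_{k,L}-m_L)\le p_k$, and the eigenvalues converge.

The shapes $(\psi_i)$ are independent of $(u_i)$, and the law of $u_i-u_{i'}$ has no atoms for $i\ne i'$. Almost surely, distinct summands of $\cH_\infty$ thus have no common eigenvalue, and every limit point of $\widetilde\varphi_{k,L}$ lies in the summand $\ell_\infty(k)$. Consequently $|x_{k,L}-y_{\ell_\infty(k),L}|$ is bounded, $\ell_L(k)=\ell_\infty(k)$ for large $L$, and $\varphi_{k,L}(x_{k,L}+\cdot)$ is precompact. For $k=1$ the limit point is non-negative, so it is unique by the Perron--Frobenius theorem.

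Finally, given $Z_\alpha$, the number of indices $i$ with $u_i+\mu_1(\psi_i)>u$ is Poisson with mean $\alpha^{-1}Z_\alpha(D)e^{-\alpha u}\int e^{\alpha\mu_1}\dd\nu$. This gives the law of $p_1$. \qed

\appendix

\section{Gaussian estimates at the centre of the spectrum}\label{a:zero}

We prove \eqref{e:BL} for $t=0$, that is, for $a_L=o(\log L)$, by computing two moments. By \eqref{e:count} we may assume that $f$ has compact support in $D$. Let $W_L$ be the left-hand side of \eqref{e:BL} and $\mathsf w$ the right-hand side, which is now deterministic. Below, $x/L$ and $y/L$ lie in the support of $f$, the shapes are restricted to the finitely many coordinates that $\Phi$ involves, and $u,u'$ are bounded.

Fix a small $\eps>0$ and suppose that $|x-y|\ge\eps L$. By \eqref{e:bulk}, $G(x,x)=g\log L+O(1)$ and $G(x,y)=O_\eps(1)$. Since $a_L=o(\log L)$, the density of $\xi_L(x)$ at $a_L+u$ is asymptotic to $(2\pi g)^{-1/2}K_L/L^2$. The joint density of $(\xi_L(x),\xi_L(y))$ at $(a_L+u,a_L+u')$ is asymptotic to the square of this quantity.

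By \eqref{e:bulk} again, $(\psi_{L,x},\psi_{L,y})$ converges in law to two independent copies of $\zeta$, and its covariances with $\xi_L(x)$ and $\xi_L(y)$ are bounded. Conditioning on values of size $o(\log L)$ for one or both of these variables does not change the limit. All these asymptotics are uniform. Hence $\E W_L\to\mathsf w$, and the pairs with $|x-y|\ge\eps L$ contribute $\mathsf w^2+O(\eps^2)+o(1)$ to $\E W_L^2$.

Suppose now that $1\le n=|x-y|<\eps L$. Then
\[
\var(\xi_L(y)\mid\xi_L(x))\ge G^{B_{n-1}}(0,0)\ge c\log(1+n)\;,
\]
and $\var(\xi_L(x)+\xi_L(y))=2g\log L+2g\log(L/n)+O(1)$. The quadratic form in the joint density at $(v,v')$ is at least $(v+v')^2/\var(\xi_L(x)+\xi_L(y))$. So the joint density at $(a_L+u,a_L+u')$ is at most
\[
\frac C{\sqrt{\log L\,\log(1+n)}}\exp\Big(-\frac{a_L^2}{g\log L}+\frac{a_L^2}{g(\log L)^2}\log\frac Ln\Big)\le C\Big(\frac{K_L}{L^2}\Big)^2\frac Ln\;.
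\]
These pairs contribute $O(\eps)$ to $\E W_L^2$, and the diagonal contributes $O(1/K_L)$. Letting $\eps\to0$, we conclude that $W_L\to\mathsf w$ in $L^2(\P)$.

\end{document}
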